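# Multiassociahedra are not always polytopal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all sufficiently large $k$ and all $n\ge 2k+4$, the sphere of $k$-triangulations of the $n$-gon is not the boundary of a convex polytope. This disproves a conjecture of Jonsson and gives a negative answer to the question of Knutson and Miller on spherical subword complexes. We also prove the conjecture of Pilaud and Santos that every $k$-triangulation is generically minimally rigid in $\mathbb R^{2k}$.

## 1. Introduction

A *$k$-triangulation* of a convex $n$-gon, $n\ge 2k+1$, is a maximal set of edges of which no $k+1$ cross pairwise. After deleting the edges common to all of them, the $k$-triangulations are the facets of a simplicial sphere $\Delta_k(n)$, the *multiassociahedron* [J]. For $k=1$ this is the non-crossing complex, dual to the associahedron. Jonsson conjectured in 2003 that $\Delta_k(n)$ is always *polytopal*, that is, the boundary complex of a simplicial polytope (see [CS] for the history).

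More generally, let $Q$ be a word in the generators of a finite Coxeter group, containing a reduced word for the longest element $w_0$. The *subword complex* $\Delta(Q)$ has as facets the complements of the reduced subwords for $w_0$. Knutson and Miller proved that it is a sphere and asked whether every spherical subword complex is polytopal [KM1, Question 6.4].

**Previous results.**

- The sphere $\Delta_k(n)$ is polytopal for $k=1$, for $n\le 2k+3$ [PS], for $(k,n)=(2,8)$ [BP], and for $(2,9)$, $(2,10)$, $(3,10)$ [CS].
- It is realizable as a complete fan for $n=2k+4$ [BCL] and in further small cases [BCL, CS].
- Root independent subword complexes are polytopal [PSt], as are double root free ones [BGS, L]. The general question is listed as open in [L] (November 2026).
- The known obstructions [CS, C] rule out only particular constructions from rigidity matrices.

**New results.** Write $1,2,3$ for the simple generators of type $A_3$.

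**Theorem A.** *For all sufficiently large $N$, the sphere $\Delta((123)^N)$ is not polytopal.*

**Corollary B.** *There is $k_0$ such that, for every $k\ge k_0$, the multiassociahedron $\Delta_k(n)$ is polytopal if and only if $n\le 2k+3$. Non-polytopal spherical subword complexes exist in each of the types $A_m$ $(m\ge3)$, $B_m$ and $D_m$ $(m\ge4)$, $E_6$, $E_7$, $E_8$ and $H_4$.*

Pilaud and Santos [PS] conjectured the following statement, which has been studied as a step towards polytopality.

**Theorem C.** *Every $k$-triangulation is a basis of the generic bar-and-joint rigidity matroid in dimension $2k$.*

This was known for $k\le2$ [PS]. Analogues for hyperconnectivity and bipartite rigidity were known for all $k$; see [C].

We do not compute $k_0$, and we do not decide polytopality for small fixed $k$ such as $k=2$.

**Method.** Our arguments loosely resemble an idea of Sammartano [S]. To find the blowup equations of a rational normal scroll, he interleaves several sequences of columns and ranks the terms of each determinantal relation by the positions of the columns involved. Each relation collapses to its leading part, and the result is a subcomplex of the non-crossing complex.

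Theorem C also uses a grading by position. For Theorem A, the three interleaved sequences are the Gale vectors of a hypothetical polytope, and a valuation plays the role of the grading. We show that if the relations among these vectors collapsed to their early terms, the signs would be inconsistent (§4). Hence all projective invariants live on a single scale, and this too is impossible (§5).

Gale duality was applied to subword complexes in [BCL]. Passing to order-homogeneous sequences is a familiar device in discrete geometry; see [P].

## 2. A homogeneous Gale configuration

The reduced words for $w_0$ in type $A_3$ are

$$121321,\ 123121,\ 123212,\ 132132,\ 132312,\ 212321,\ 213213,\ 213231$$

and their *mirror images*, obtained by exchanging $1$ and $3$. This set of sixteen words is closed under reversal.

A *token* is a pair $x=(s,t)$ with *letter* $s\in\{1,2,3\}$ and *time* $t\in\mathbb Q$. In a set of tokens the times are always assumed distinct, so the set spells a word when read in order of time.

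A set of six tokens is *reduced* if it spells one of the sixteen words. A set of five tokens is *admissible* if it is contained in a reduced set. An admissible word contains a $2$ and has at most three copies of each letter.

If $Q'$ is a subword of $Q$ containing a reduced word for $w_0$, then $\Delta(Q')$ is a link in $\Delta(Q)$. Links in polytopal spheres are polytopal. So to prove Theorem A we assume, until the end of §5, that $\Delta((123)^N)$ is polytopal for every $N\ge6$, and we derive a contradiction.

**Lemma 1.** *There are a real closed field $K$ and vectors $\gamma(x)\in K^5$, one for each token, with the following properties.*

**(C)** *The six vectors of a reduced set have a linear dependence with positive coefficients, and any five of them form a basis.*

**(H)** *Put $\Gamma(t)=(\gamma(1,t),\gamma(2,t),\gamma(3,t))$. For every first-order formula $\varphi$ in the language of ordered rings, the truth of $\varphi(\Gamma(t_1),\dots,\Gamma(t_r))$ is the same for all $t_1<\dots<t_r$.*

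*Proof.* A polytope realizing $\Delta((123)^N)$ has $3N$ vertices and dimension $3N-6$, so its Gale transform lies in $\mathbb R^5$. Let $\gamma(s,t)$ be the Gale vector of the letter $s$ in the $t$-th block. A reduced set is the complement of a facet, so Gale duality gives (C) for times in $\{1,\dots,N\}$.

Regard (C), (H) and the axioms of real closed fields as sentences in constants naming the coordinates of all the $\gamma(x)$. Any finite set of these sentences involves finitely many times and formulas. By Ramsey's theorem it is satisfied by a subsequence of the real configuration above when $N$ is large. The compactness theorem gives the result. ∎

## 3. Determinants

For a set $W$ of five tokens, let $[W]$ be the absolute value of the determinant of its vectors. It is positive if $W$ is admissible. By (C) and Cramer's rule, every reduced set $X$ satisfies

$$\sum_{x\in X}[X\setminus x]\,\gamma(x)=0. \tag{1}$$

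### The braid identity

Call $u(ss')v$ a *braid pattern* if $u\,ss's\,v$ is one of the sixteen words. Then $u\,s'ss'\,v$ is one of them too. We use the patterns

$$(12)321,\qquad 123(21),\qquad 1(23)12,\qquad 21(32)1$$

and their mirror images.

**Lemma 2.** *Let $u(ss')v$ be a braid pattern, and take seven tokens spelling $u\,ss'ss'\,v$. Let $Y$ consist of the three tokens of $u$ and $v$, and let $x_1,\dots,x_4$ be the others, in order. Put $p_{ij}=[Y\cup\{x_i,x_j\}]$. Then*

$$p_{13}\,p_{24}=p_{12}\,p_{34}+p_{14}\,p_{23}. \tag{2}$$

*Proof.* Put $d_{ij}=(-1)^{i+j}\det(\gamma(Y),\gamma(x_i),\gamma(x_j))$. By (C), a positive combination of $\gamma(x_1),\gamma(x_2),\gamma(x_3)$ lies in the span of $\gamma(Y)$. Hence $d_{12},d_{13},d_{23}$ have the same sign. Likewise $d_{23},d_{24},d_{34}$ have the same sign. By (H), so do $d_{12}$ and $d_{14}$. Now apply the Plücker relation $d_{13}d_{24}=d_{12}d_{34}+d_{14}d_{23}$. ∎

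### Invariants and frames

An *invariant* is a finite product $\prod_W[W]^{n_W}$ over admissible sets, with $n_W\in\mathbb Z$ and $\sum_{W\ni x}n_W=0$ for every token $x$. Its *times* are those of the tokens involved. Its value is unchanged if we rescale the vectors by positive scalars or apply an invertible linear map.

A *frame* is a set $A=\{a_1,\dots,a_6\}$ spelling $121321$. We *normalize* with respect to $A$ as follows. Rescale its vectors positively so that their sum is zero, and change coordinates so that the first five are the standard basis. Then $[A\setminus a_p]=1$ for all $p$.

Let $x$ be a token earlier than $A$. According as its letter is $1$, $2$ or $3$, put $z=1$, $3$ or $6$. Then $\{x\}\cup(A\setminus a_z)$ spells $121321$, $212321$ or $312132$. By (C),

$$\gamma(x)=-\sum_{p\ne z}D_p\,\gamma(a_p),\qquad D_p>0.$$

Rescale $\gamma(x)$ so that $\max_p D_p=1$. Its coordinates now lie in $[-1,1]$. Moreover $[W_x]=1$ for some admissible set $W_x$ consisting of $x$ and four tokens of $A$.

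Write $\|W\|$ for the value of $[W]$ after this normalization. The normalization is first-order definable, so (H) applies to it.

**Lemma 3.** *If $W$ is admissible and earlier than $A$, then $\|W\|$ is the value of an invariant involving only tokens of $W\cup A$.*

*Proof.* Let $b_p$ be the number of $x\in W$ with $a_p\in W_x$. Then $\sum_p b_p=20$, so $\sum_{p\ne q}(4-b_p)=b_q$ for each $q$. Therefore

$$[W]\,\prod_{x\in W}[W_x]^{-1}\prod_{p=1}^6[A\setminus a_p]^{4-b_p}$$

is an invariant. Evaluating it after normalization gives $\|W\|$. ∎

## 4. Later invariants bound earlier ones

**Proposition 4.** *For every invariant $\mu$ with negative times, there are an invariant $\mu'$ with positive times and $c\in\mathbb N$ such that $\mu\le c\mu'$.*

The proof occupies this section.

### 4.1. Passing to the residue field

Let $\mathcal O$ be the set of $y\in K$ with $|y|\le c\mu'$ for some $c\in\mathbb N$ and some invariant $\mu'$ with positive times. This is a convex subring of $K$, hence a valuation ring. Its residue field $\kappa$ is ordered, and nonnegative elements have nonnegative residues. Invariants with positive times are units of $\mathcal O$.

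Normalize with respect to a frame whose times exceed $1$. Call a token *early* if its time is negative, and *late* if its time lies in $(0,1)$. An invariant with negative times is a product of powers of the $\|W\|$ with $W$ early and admissible. So it suffices to prove that these $\|W\|$ are units.

The normalized vectors lie in $\mathcal O^5$. In this section, linear algebra on tokens refers to their residue vectors in $V=\kappa^5$. These vectors are nonzero, since $\|W_x\|=1$. Five tokens $W$ form a basis exactly when $\|W\|$ is a unit.

We separate early from late letters by a bar, as in $12|321$. Whether a set of tokens is independent depends only on its barred word. Indeed, independence means that $1\le c\mu'|m|$ for some maximal minor $m$, some $c\in\mathbb N$ and some invariant $\mu'$ with positive times. By (H), this condition is preserved by order automorphisms of $\mathbb Q$ fixing $0$ and every time $\ge1$.

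Let $F_s\subseteq V$ be the span of the early tokens with letter $s$, and $E_s$ the span of the late ones. The *space* of a token is the corresponding $F_s$ or $E_s$. A *circuit* is a minimal dependent set.

**Lemma 5.** *The span of a circuit contains the space of each of its tokens. Consequently, a set of tokens is independent if and only if, for each subset $C$, the sum of the spaces of the tokens of $C$ has dimension at least $|C|$.*

*Proof.* Let $x$ belong to a circuit $C$, and let $d$ be the dimension of its space. Some $d$ tokens with the same letter as $x$ and on the same side of the bar are independent, so any $d$ such tokens are. Choose them with times close to that of $x$. Substituting any of them for $x$ preserves the barred word of $C$, so each lies in the span of the independent set $C\setminus x$. This proves the first claim. The second follows because every dependent set contains a circuit. ∎

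In particular, permuting letters on one side of the bar does not affect independence. We need two further rules.

By Lemma 3, every late admissible set is a basis. The words $12121$, $32323$, $22321$ and $11321$ give

$$\dim E_s\ge3,\qquad E_1+E_2=E_2+E_3=V,\qquad \dim(E_1+E_3)\ge4. \tag{3}$$

Together with Lemma 5, this gives the first rule.

**(E)** *If a circuit has at most five tokens and contains a late token, then it has at least four tokens. It cannot contain a late $2$ together with a late $1$ or $3$.*

All terms of (2) are nonnegative elements of $\mathcal O$. If $p_{12}$ and $p_{34}$ are units, then so are $p_{13}$ and $p_{24}$. This gives the second rule.

**(B)** *If a braid pattern $u(ss')v$ is a basis, with the pair in parentheses on one side of the bar, then $u\,ss\,v$ and $u\,s's'\,v$ are bases, with the bar in the same place.*

### 4.2. Producing bases

Put $U=F_1+F_2+F_3$ and $j=\dim U$, so $1\le j\le5$. Each statement below also holds for mirror images.

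**(i)** *The word $1|2321$ is a basis.*

A circuit in it would contain a late token, and so at least three late tokens by (E). Any three of them include a $2$ and another letter, contradicting (E).

**(ii)** *If $j\ge2$, then $12|321$ and $21|221$ are bases. Also $\dim F_s\ge2$ and $\dim(U+E_s)\ge4$ for all $s$.*

Since $F_2\ne0$, we may assume by symmetry that $\dim(F_1+F_2)\ge2$. Then the early letters of $12|321$ are independent. By (E), the only possible circuit in this word is $12|31$. Its span would have dimension $3$ and contain $E_1+E_3$, contradicting (3). So $12|321$ is a basis.

Applying (B) to $(12)|321$ gives $\dim F_1,\dim F_2\ge2$. The mirror argument therefore applies as well. Applying (B) to $21|(32)1$ gives the bases $21|331$ and $21|221$. These and their mirror images give $\dim(U+E_s)\ge4$.

**(iii)** *If $j\ge3$, then $123|21$, $122|12$ and $223|21$ are bases. Also $U+E_s=V$ for all $s$, and $\dim(F_s+F_{s'})\ge3$ for $s\ne s'$.*

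The early letters of $123|21$ are independent by Lemma 5 and (ii). By (E), a circuit in this word would consist of all three early tokens and one late token. Its span would have dimension $3$ and contain some $U+E_s$, contradicting (ii). So $123|21$ is a basis.

Apply (B) to $123|(21)$, $1(23)|12$ and $(12)3|21$. We obtain the bases

$$123|11,\quad 123|22,\quad 122|12,\quad 133|12,\quad 223|21.$$

These and their mirror images give the remaining claims.

**(iv)** *If $j\ge4$, then $1232|1$ is a basis and $\dim(F_1+F_2)\ge4$.*

The early letters are independent by Lemma 5, (ii) and (iii). A circuit would therefore contain the late token and at least three early tokens. It cannot contain early tokens of all three letters, because $U+E_1=V$. The remaining candidates, $122|1$ and $232|1$, are independent by (iii). So $1232|1$ is a basis. Applying (B) to $21(32)|1$ gives the basis $2122|1$, and hence the dimension bound.

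**(v)** *If $j=5$, then every early admissible set is a basis.*

By Lemma 5 and (ii)–(iv), $12321|$ is a basis. Applying (B) to $(12)321|$ and $21(32)1|$ gives the bases $11321|$, $22321|$ and $21221|$. These and their mirror images show that

$$\dim F_s\ge3,\qquad F_1+F_2=F_2+F_3=V,\qquad \dim(F_1+F_3)\ge4.$$

An admissible word contains a $2$ and has at most three copies of each letter, so Lemma 5 applies.

### 4.3. The sign obstruction

By (v), it remains to exclude $j\le4$. Take $j+2$ early tokens spelling the word in the middle column below. Three of them are underlined. Let $T$ be the set of the other $j-1$.

$$
\begin{array}{c|c|ccc}
j&\text{early tokens}&&\text{reduced sets}&\\ \hline
1&\underline1\,\underline2\,\underline3&12|3212&13|2312&23|2123\\
2&\underline1\,\underline2\,3\,\underline2&123|212&132|312&232|123\\
3&\underline2\,1\,\underline2\,3\,\underline2&2123|21&2132|13&1232|12\\
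4&\underline1\,2\,\underline1\,3\,2\,\underline1&12132|1&12321|2&21321|3
\end{array}
$$

For each underlined token $x$, the set $T\cup\{x\}$ is a basis of $U$. For $j=1$ this holds because residue vectors are nonzero. For $j=2,3,4$ it follows from Lemma 5 and (ii), (iii), (iv) respectively.

For each pair $x,y$ of underlined tokens, the table extends $T\cup\{x,y\}$ by late tokens to a reduced set $X$. We check that $X$ spans $V$.

- If $j=1$, then $X$ contains $1|3212$, $1|2312$ or $3|2123$. These are bases by (i).
- If $j=2$, then $X$ contains $12|212$, $12|312$ or $32|123$. These are bases by (ii).
- If $j\in\{3,4\}$, then $X\setminus y$ is a basis. Otherwise a circuit in it would contain a late token, say with letter $s$. By Lemma 5 and (iii), the other four tokens of $X\setminus y$ would then span $U+E_s=V$, which is impossible.

So $X$ has a unique dependence up to scale. The residue of (1) is such a dependence: it is nonzero because $X$ contains a basis, and its coefficients are nonnegative.

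The $j+1$ tokens of $T\cup\{x,y\}$ lie in $U$, so they are already dependent, and the dependence is supported on them. The coefficients of $x$ and $y$ are nonzero because $T\cup\{y\}$ and $T\cup\{x\}$ are independent. Thus $x$ and $y$ point in opposite directions in the line $U/\operatorname{span}T$.

Three nonzero vectors in a line over an ordered field cannot be pairwise opposite. Hence $j=5$, and Proposition 4 follows. ∎

## 5. Proof of Theorem A

### 5.1. A single scale

Let $\tau$ be a set of eleven times. Put a frame at the last six and normalize. Let $B(\tau)\ge1$ be the largest of the numbers $\|W\|^{\pm1}$, where $W$ runs over the admissible sets at the first five times. By Lemma 3, $B(\tau)$ is the value of an invariant with times in $\tau$.

Conversely, an invariant with times in an open interval $J$ is at most $B(\tau)^c$ for some $\tau\subset J$ and $c\in\mathbb N$. To see this, evaluate it after normalizing with respect to a later frame inside $J$.

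Proposition 4 therefore gives $B(\sigma)\le cB(\tau)^c$ for some $c\in\mathbb N$, some negative $\sigma$ and some positive $\tau$. By (H), this inequality holds whenever $\sigma$ entirely precedes $\tau$.

Reversing time preserves (C), (H) and the class of invariants. So Proposition 4 also holds with "negative" and "positive" exchanged, and we get a bound of the same form whenever $\tau$ entirely precedes $\sigma$. Comparing two arbitrary sets with a third that is later than both, we find $c\in\mathbb N$ such that

$$B(\sigma)\le cB(\tau)^c\qquad\text{for all }\sigma,\tau. \tag{4}$$

Fix a set $\tau_0$ of eleven positive times, normalize with respect to its frame, and put $B=B(\tau_0)$. From now on all sets $W$ have negative times. They satisfy $\|W\|\le120$. By (4), the admissible ones also satisfy

$$\|W\|\ge c^{-1}B^{-c}. \tag{5}$$

The element $B$ exceeds every integer. Otherwise (5) would give a positive rational lower bound $\varepsilon$. Cover $[-1,1]^5$ by finitely many boxes of side less than $\varepsilon/120$. Two tokens with letter $1$ and negative times have their vectors in the same box. Extend them to a set $W$ spelling $11321$. This set is admissible and $\|W\|<\varepsilon$, a contradiction.

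### 5.2. Orders of magnitude depend only on content

For $y\in K$ bounded in absolute value by an integer, define

$$\ell(y)=\sup\{q\in\mathbb Q: B^q\le|y|\}\in[-\infty,0].$$

Since $B$ is infinite, $\ell(yz)=\ell(y)+\ell(z)$ and $\ell(y+z)\le\max(\ell(y),\ell(z))$. Equality holds in the latter if $y,z\ge0$ or if $\ell(y)\ne\ell(z)$.

By (H), the number $f(w)=\ell(\|W\|)$ depends only on the word $w$ spelled by $W$. By (5), it is finite for admissible words.

**Lemma 6.** *The value $f(w)$ depends only on the content of $w$, that is, on the number of copies of each letter.*

*Proof.* Otherwise $f(w)>f(w')$ for some words $w=u\,ss'\,v$ and $w'=u\,s's\,v$. Fix tokens $Y$ for $u$ and $v$. Between $u$ and $v$ place tokens $x_1,y_1,x_2,y_2,x_3,y_3$ in this order, where the $x_i$ have letter $s$ and the $y_i$ have letter $s'$.

The $3\times3$ matrix with entries $\det(\gamma(Y),\gamma(x_i),\gamma(y_h))$ is singular, because the bilinear form $\det(\gamma(Y),\cdot,\cdot)$ has rank at most $2$. Its entries have $\ell=f(w)$ on and above the diagonal, and $\ell=f(w')$ below it. So in its determinant the diagonal term has strictly larger $\ell$ than every other term. The determinant is therefore nonzero, a contradiction. ∎

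### 5.3. The dependence on content is linear

Write $f_{abd}$ for the value of $f$ on words with $a$ ones, $b$ twos and $d$ threes. The admissible words have the ten contents

$$221,\ 122,\ 131,\ 311,\ 113,\ 212,\ 230,\ 032,\ 320,\ 023.$$

The first three are linearly independent vectors. Subtract a linear function of the content from $f$ to obtain $g$ with $g_{221}=g_{122}=g_{131}=0$. We show that $g$ vanishes on all ten contents.

Apply $\ell$ to (2) for the patterns $(12)321$ and $21(32)1$ and their mirror images. This gives

$$g_{311}+g_{131}=2g_{221},\qquad g_{113}+g_{131}=2g_{122},$$
$$g_{212}+g_{230}=2g_{221},\qquad g_{212}+g_{032}=2g_{122}.$$

Hence $g_{311}=g_{113}=0$ and $g_{230}=g_{032}=-g_{212}$.

Next let $\{s,s',s''\}=\{1,2,3\}$. Consider the three-term Plücker relation for three fixed tokens of content $\eta$ and four further tokens with letters $s,s,s',s''$. Writing $e_s$ for the content of the single letter $s$, it gives

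$$g(\eta+2e_s)+g(\eta+e_{s'}+e_{s''})\le g(\eta+e_s+e_{s'})+g(\eta+e_s+e_{s''}).$$

We use four instances:

$$
\begin{array}{ll}
\eta=111,\ s=2:&g_{131}+g_{212}\le g_{221}+g_{122},\\
\eta=120,\ s=3:&g_{122}+g_{230}\le g_{221}+g_{131},\\
\eta=210,\ s=3:&g_{212}+g_{320}\le g_{311}+g_{221},\\
\eta=210,\ s=2:&g_{230}+g_{311}\le g_{320}+g_{221}.
\end{array}
$$

The first two say $g_{212}\le0$ and $g_{230}\le0$, so $g_{212}=g_{230}=g_{032}=0$. The last two then give $g_{320}=0$, and their mirror images give $g_{023}=0$.

Thus there are real numbers $\lambda_1,\lambda_2,\lambda_3$ such that

$$\ell(\|W\|)=\sum_{(s,t)\in W}\lambda_s$$

for every admissible $W$ with negative times. In an invariant these contributions cancel token by token. So every invariant with negative times is at most $B^q$ for every rational $q>0$.

In particular, $B(\sigma)\le B^{1/(2c)}$ for any set $\sigma$ of eleven negative times. By (4),

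$$B\le cB(\sigma)^c\le cB^{1/2}.$$

Hence $B\le c^2$, although $B$ exceeds every integer. This contradiction proves Theorem A. ∎

## 6. Proof of Corollary B

The sphere $\Delta_k(2k+4)$ is isomorphic to the type $A_3$ subword complex $\Delta((123)^k\,123121)$ [St, CLS]. It has $\Delta((123)^k)$ as a link, so it is not polytopal for large $k$. Moreover, $\Delta_k(n)$ is a link in $\Delta_k(n+1)$ [CS, Lemma 2.3]. This settles all $n\ge2k+4$. The cases $n\le2k+3$ are polytopal [PS].

Each listed Coxeter group has a standard parabolic subgroup of type $A_3$. Let $w$ be the longest element of this subgroup, and let $R$ be a reduced word for $ww_0$. A reduced subword for $w_0$ in $(123)^NR$ uses at most six letters of $(123)^N$, so it uses all of $R$. Hence $\Delta((123)^NR)$ is isomorphic to the complex of Theorem A. ∎

## 7. Proof of Theorem C

Let $G$ be a $k$-triangulation with vertices $1,\dots,n$ in cyclic order. It has $2kn-\binom{2k+1}{2}$ edges (see [PS]), which is the rank of the generic rigidity matroid in dimension $2k$.

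The rigidity matrix is half the Jacobian matrix of the squared edge lengths. By the Jacobian criterion, it suffices to show that the squared lengths of the edges of $G$ are algebraically independent. After a complex linear change of coordinates they are

$$d_{ij}=\sum_{a=1}^k(x_{ia}-x_{ja})(y_{ia}-y_{ja}),\qquad i<j.$$

Grade by position: put $\deg x_{ia}=-i$ and $\deg y_{ia}=i$. The terms of $d_{ij}$ have degrees $j-i$, $0$ and $i-j$. Its leading form is therefore $-m_{ij}$, where

$$m_{ij}=\sum_{a=1}^k x_{ia}y_{ja}.$$

Suppose a nonzero polynomial in variables $z_{ij}$, $ij\in G$, vanishes at the $d_{ij}$. Give $z_{ij}$ degree $j-i$. The top-degree part of the polynomial then vanishes at the $-m_{ij}$. So it suffices to show that the $m_{ij}$, $ij\in G$, are algebraically independent.

This is Crespo Ruiz's theorem on bipartite rigidity [C], and it can be seen as follows. The $m_{ij}$ with $i<j$ are the entries above the diagonal of a generic matrix of rank $k$. Their ideal of relations is the ladder determinantal ideal generated by the $(k+1)$-minors of $(z_{ij})$ lying entirely above the diagonal [N]. These minors form a Gröbner basis whose leading terms are their main diagonals ([KM2, Theorem B], after reversing the order of the columns).

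Hence the leading monomial of any nonzero relation is divisible by some

$$z_{i_1j_1}\cdots z_{i_{k+1}j_{k+1}},\qquad i_1<\dots<i_{k+1}<j_1<\dots<j_{k+1}.$$

These $k+1$ edges cross pairwise, so they cannot all lie in $G$. Thus no nonzero relation involves only edges of $G$. ∎
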